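\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{openproblem}[theorem]{Open problem}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\boxi}{\operatorname{boxicity}}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\lex}{\leq_{\mathrm{lex}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bw}{\mathbf{w}}

\title{Three Permutations and the Chromatic Number\\ of Triangle-Free Box Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

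\begin{document}
\maketitle

\begin{abstract}
In 1965, Burling found triangle-free intersection graphs of $n$ axis-parallel boxes in $\R^3$ whose chromatic number has order $\log\log n$. The standard upper bound is $O(\log n)$, and Tomon asked whether a growth much faster than Burling's is possible in any fixed dimension. We show that it is possible already in $\R^3$, where the chromatic number can be at least $(1-o(1))\log n/\log\log n$. This determines the maximum up to a factor of $O(\log\log n)$. We also obtain chromatic number $(\log n)^{1/2-o(1)}$ in $\R^3$ for every fixed girth, and show that the maximum for triangle-free graphs in $\R^d$ is $(\log n)^{\Theta(d)}$. The boxes come from a hypergraph whose disjoint edges are separated by three lexicographic permutations.
\end{abstract}

\section{Introduction}

A \emph{$d$-box} is a product of $d$ closed intervals of the real line. The \emph{boxicity} of a graph $G$, written $\boxi(G)$, is the least $d$ for which $G$ is the intersection graph of a family of $d$-boxes. We write $\chi(G)$ and $\alpha(G)$ for the chromatic number and the independence number of $G$. This paper is about the following quantity.

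\begin{definition}
\label{definitionF}
For positive integers $d$ and $n$, let $f_d(n)$ be the largest chromatic number of a triangle-free graph on $n$ vertices with boxicity at most $d$.
\end{definition}

The question goes back to Asplund and Gr\"unbaum \cite{AG}, who proved in 1960 that $f_2(n)\leq 6$. In 1965, Burling \cite{Burling} showed that there is no such bound in three dimensions. His graphs give $f_3(n)\in\Omega(\log\log n)$. In the other direction, a folklore halving argument gives $f_d(n)\in O(\log^{d-2}n)$, which leaves an exponential gap for $d=3$.

Burling's graphs have been studied closely since then. Pawlik et al.\ \cite{Pawlik} represented them by segments in the plane, and Walczak \cite{Walczak} showed that their fractional chromatic number is unbounded too. Krawczyk, Pawlik and Walczak \cite{KPW} proved that $\log\log n$ is the right order of growth for triangle-free overlap graphs of rectangles, a class that contains Burling's graphs. Davies \cite{Davies} used Ramsey theory to construct graphs of boxicity $3$ with arbitrarily large girth and chromatic number.

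More is known when large cliques are allowed. For $d\geq3$, Tomon \cite{Tomon} constructed $n$-vertex graphs of boxicity at most $d$ with clique number at most $\omega$ and chromatic number $\Omega\big(\omega(\log n/\log\log n)^{d-2}\big)$, provided that $c\log n/\log\log n\leq\omega\leq n^{1-\varepsilon}$. He pointed out that this says nothing about bounded clique number, and left open whether $f_d(n)$ can grow much faster than $\log\log n$ \cite[Section 1.3]{Tomon}. As far as we know, the order of Burling's lower bound has not been improved in any fixed dimension. We answer Tomon's question in the affirmative for every $d\geq3$.

We present our construction in the language of Basavaraju, Chandran, Mathew and Rajendraprasad \cite{BCMR}, who described boxicity in terms of permutations.

\begin{definition}[\cite{BCMR}]
\label{definitionSuitable}
A permutation of the vertices of a hypergraph $H$ \emph{separates} two edges if it lists one of them entirely before the other. A family of permutations is \emph{pairwise suitable} for $H$ if any two disjoint edges are separated by some member. The least size $\pi(H)$ of such a family is the \emph{separation dimension} of $H$.
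\end{definition}

They proved that $\pi(H)$ is the boxicity of the line graph of $H$. They also separated the edges of the $k$-dimensional hypercube by rearranging the $k$ positions of its words and then sorting the words lexicographically. For the hypercube, $\Theta(\log\log k)$ permutations are necessary and sufficient \cite[Section 3.8]{BCMR}. We use similar orders for a graph on words in which adjacency is one-sided. This graph is triangle-free and has no large independent set, yet three permutations suffice whatever the length of the words.

Two further debts should be recorded. Reading a word from both ends is a familiar way to build point sets for thin rectangles; see Chazelle \cite{Chazelle} and Pach and Tardos \cite{PT}. Small independent sets were obtained from the many scales of such rectangles by Chen, Pach, Szegedy and Tardos \cite{CPST} and by Tomon \cite{Tomon}.

\subsection{Summary of results}

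Each of our lower bounds on $\chi$ is proved through an upper bound on $\alpha$, so it holds for the fractional chromatic number as well. The main result is the first one.

\begin{enumerate}
\item There are triangle-free graphs on $n$ vertices with boxicity at most $3$ and independence number at most $(1+o(1))\,n\log\log n/\log n$. Consequently,
$$(1-o(1))\frac{\log n}{\log\log n}\ \leq\ f_3(n)\ \leq\ 6(\log n+1)
\qquad\mbox{(Theorems \ref{theoremUpper} and \ref{theoremTriangleFree}).}$$
The construction is explicit. By repeating boxes, it also extends the three-dimensional case of Tomon's bound to every clique number $\omega\geq2$ below his range (Corollary \ref{corollaryOmega}).

\item For all $g\geq3$ and $n\geq16$, there is a graph $G$ on $n$ vertices with boxicity at most $3$, girth greater than $g$, and
$$\chi(G)\geq\frac{c}{\log\log n}\sqrt{\frac{\log n}{g}}
\qquad\mbox{(Theorem \ref{theoremGirth}),}$$
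where $c>0$ is an absolute constant. This is a quantitative form of the theorem of Davies for boxes, in which the power of $\log n$ does not depend on the girth. It is proved by passing to a random induced subgraph of the first construction.

\item For fixed $d\geq3$ and $\omega\geq2$, there are graphs on $n$ vertices with boxicity at most $d$, clique number at most $\omega$, and chromatic number
$$\Omega\left(\Big(\frac{\log n}{\log\log n}\Big)^{(1-1/\omega)\floor{d/3}}\right)
\qquad\mbox{(Theorem \ref{theoremHigher}).}$$
In particular, $f_d(n)=(\log n)^{\Theta(d)}$ for fixed $d\geq 3$ and large $n$. Here we multiply copies of the first construction and use a hash family to remove the large cliques.
\end{enumerate}

We do not remove the factor $\log\log n$ from the first result, and we do not find the exact power of $\log n$ for $d\geq4$.

\subsection{Outline of the paper}

Section \ref{sectionNotation} fixes notation. In Section \ref{sectionConstruction} we define the graphs that are used throughout and find their three permutations. Section \ref{sectionUpper} recalls the upper bound, and Section \ref{sectionLower} contains the three lower bounds. The remaining gaps are discussed in Section \ref{sectionOpen}.

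\subsection{Notational note}
\label{sectionNotation}

All graphs and hypergraphs are finite. The \emph{line graph} $L(H)$ of a hypergraph $H$ has the edges of $H$ as its vertices, two of them being adjacent when they intersect. We put $[k]=\{1,\ldots,k\}$, and write $\log$ and $\ln$ for logarithms to the bases $2$ and $e$.

For a word $w=w_1\cdots w_k$ of integers, $w_{<s}$ denotes $w_1\cdots w_{s-1}$; the words $w_{\leq s}$ and $w_{>s}$ are defined in the same manner. The \emph{lexicographic order} $\lex$ compares two words at the first position where they differ, and the \emph{colexicographic order} compares them at the last such position. Note that $x\lex y$ implies $x_{<s}\lex y_{<s}$. An \emph{interval} of a linear order is a set that contains everything lying between two of its elements. An \emph{$s$-line} of $[m]^k$ is a set of $m$ words that agree in all positions other than $s$. For each $s$, there are $m^{k-1}$ such lines, and they partition $[m]^k$.

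\section{A pairwise suitable family of three permutations}
\label{sectionConstruction}

We begin with the link between permutations and boxes.

\begin{theorem}[Basavaraju, Chandran, Mathew and Rajendraprasad \cite{BCMR}]
\label{theoremBCMR}
If a hypergraph $H$ with non-empty edges has a pairwise suitable family of $d\geq1$ permutations, then $\boxi(L(H))\leq d$.
\end{theorem}

Indeed, give each vertex of $H$ the point of $\R^d$ that records its $d$ ranks, and give each edge the smallest box containing its points. The boxes of intersecting edges share a point, while those of separated edges are disjoint.

\begin{definition}
\label{definitionG}
For integers $k,m\geq2$, the graph $G_{k,m}$ has vertex set $[k]\times[m]^k$. The vertex $(s,w)$ has \emph{level} $s$ and \emph{word} $w$. Vertices of the same level are not adjacent. For $r<s$, the vertices $(r,x)$ and $(s,y)$ are adjacent if and only if
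$$x_s<y_s\quad\mbox{and}\quad x_i=y_i\ \mbox{ for all } i\neq s.$$
Such an edge has \emph{tail} $(r,x)$, \emph{head} $(s,y)$ and \emph{direction} $s$.
\end{definition}

\begin{lemma}
\label{lemmaTriangle}
The graph $G_{k,m}$ is triangle-free.
\end{lemma}
\begin{proof}
A triangle would have vertices $(r,x)$, $(s,y)$ and $(t,z)$ with $r<s<t$. Both $x$ and $y$ agree with $z$ outside position $t$, so $x_s=z_s=y_s$. But the edge between $(r,x)$ and $(s,y)$ requires $x_s<y_s$.
\end{proof}

We now express $G_{k,m}$ as a line graph. Add a loop at each vertex $v$ of $G_{k,m}$, and regard $v$ as both its tail and its head. Call the edges and the loops \emph{arcs}. Let $H_{k,m}$ be the hypergraph whose vertices are the arcs and which has, for each $v\in V(G_{k,m})$, an edge $e_v$ consisting of the arcs incident with $v$. The loops make these sets distinct and non-empty, and $L(H_{k,m})$ is isomorphic to $G_{k,m}$.

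\begin{theorem}
\label{theoremThree}
For all $k,m\geq2$, we have $\pi(H_{k,m})\leq3$, and therefore $\boxi(G_{k,m})\leq3$.
\end{theorem}
\begin{proof}
Let $W=\{0,1,\ldots,m\}^k$. To an arc $a$ with tail $(r,x)$ and head $(s,y)$ we attach three \emph{keys} in $W$:
$$\kappa_1(a)=x,\qquad \kappa_2(a)=y,\qquad \kappa_3(a)=x_1\cdots x_{r-1}\,0\,x_{r+1}\cdots x_k.$$
The permutation $\sigma_1$ sorts the arcs lexicographically by $\kappa_1$, the permutation $\sigma_2$ sorts them lexicographically by $\kappa_2$, and the permutation $\sigma_3$ sorts them colexicographically by $\kappa_3$. Ties are broken in any way.

For a vertex $v=(s,w)$ of $G_{k,m}$, put
\begin{eqnarray*}
I_1(v)&=&\{z\in W:\ z_{<s}=w_{<s}\ \mbox{ and }\ z\lex w\},\\
I_2(v)&=&\{z\in W:\ z_{\leq s}=w_{\leq s}\ \mbox{ and }\ w\lex z\},\\
I_3(v)&=&\{z\in W:\ z_{>s}=w_{>s}\ \mbox{ and }\ z_s<w_s\}.
\end{eqnarray*}
The first two sets are intervals of the lexicographic order, and the third is an interval of the colexicographic order.

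\begin{claim}
\label{claimKeys}
If $a\in e_v$, then $\kappa_i(a)\in I_i(v)$ for $i=1,2,3$.
\end{claim}

Let $v=(s,w)$, and suppose first that $v$ is the tail of $a$; this includes the loop. Then $\kappa_1(a)=w\in I_1(v)$. The key $\kappa_2(a)$ either equals $w$ or arises from $w$ by raising a letter in a position after $s$, so it lies in $I_2(v)$. The key $\kappa_3(a)$ arises from $w$ by lowering $w_s\geq1$ to $0$, so it lies in $I_3(v)$.

Otherwise, $v$ is the head of $a$ and the tail is some $(r,x)$ with $r<s$, where $x$ arises from $w$ by lowering the letter in position $s$. Then $\kappa_1(a)=x\in I_1(v)$ and $\kappa_2(a)=w\in I_2(v)$. The key $\kappa_3(a)$ agrees with $x$ from position $s$ onwards, so it lies in $I_3(v)$. This proves Claim \ref{claimKeys}.

\begin{claim}
\label{claimSeparate}
If $I_i(u)\cap I_i(v)\neq\emptyset$ for $i=1,2,3$, then $u$ and $v$ are equal or adjacent.
\end{claim}

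Let $u=(r,x)$ and $v=(s,y)$, where $r\leq s$.

\medskip
\noindent\emph{Case} 1 ($r=s$). A common element of $I_2(u)$ and $I_2(v)$ shows that $x_{\leq s}=y_{\leq s}$. A common element of $I_3(u)$ and $I_3(v)$ shows that $x_{>s}=y_{>s}$. So $u=v$.

\medskip
\noindent\emph{Case} 2 ($r<s$). For $z\in I_1(u)\cap I_1(v)$, we have $y_{<s}=z_{<s}\lex x_{<s}$. For $z\in I_2(u)\cap I_2(v)$, we have $x_{<s}\lex z_{<s}=y_{<s}$. Hence $x_{<s}=y_{<s}$. Finally, let $z\in I_3(u)\cap I_3(v)$. Since $z_{>r}=x_{>r}$ and $s>r$, we get $x_s=z_s<y_s$ and $x_{>s}=z_{>s}=y_{>s}$. So $u$ and $v$ are adjacent, and Claim \ref{claimSeparate} is proved.

\medskip
Now let $e_u$ and $e_v$ be disjoint. By Claim \ref{claimSeparate}, the intervals $I_i(u)$ and $I_i(v)$ are disjoint for some $i$, so one of them precedes the other. By Claim \ref{claimKeys}, $\sigma_i$ separates $e_u$ and $e_v$. Thus $\{\sigma_1,\sigma_2,\sigma_3\}$ is pairwise suitable for $H_{k,m}$, and Theorem \ref{theoremBCMR} gives the bound on the boxicity.
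\end{proof}

\section{Upper bounds}
\label{sectionUpper}

The following bound is folklore (see \cite{Tomon}). We include its short proof for comparison with the lower bounds.

\begin{theorem}
\label{theoremUpper}
For $d\geq2$ and $n\geq1$, we have $f_d(n)\leq6(\floor{\log n}+1)^{d-2}$.
\end{theorem}
\begin{proof}
The case $d=2$ is the theorem of Asplund and Gr\"unbaum \cite{AG}. Given $n$ boxes in $\R^d$ with $d\geq3$, let $y$ be the $\ceil{n/2}$-th smallest left end-point in the last coordinate. At most $\floor{n/2}$ boxes lie strictly on either side of the hyperplane $x_d=y$, and the two sides can use the same colours. The boxes that meet the hyperplane have the same intersection graph as their sections by it. Hence $f_d(n)\leq f_{d-1}(n)+f_d(\floor{n/2})$, where $f_d(0)=0$. Iterating gives $f_d(n)\leq(\floor{\log n}+1)f_{d-1}(n)$.
\end{proof}

\subsubsection*{Tightness of Theorem \ref{theoremUpper}}

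For $d=3$, Theorem \ref{theoremTriangleFree} shows that this bound is tight up to a factor of $O(\log\log n)$. For larger $d$, Theorem \ref{theoremHigher} shows that the exponent must grow linearly with $d$.

\section{Lower bounds}
\label{sectionLower}

We use $\chi(G)\geq|V(G)|/\alpha(G)$ throughout. The next observation allows us to prescribe the number of vertices.

\begin{observation}
\label{observationPadding}
Let $G'$ be a graph on $n'\leq n$ vertices. Take $\ceil{n/n'}$ disjoint copies of $G'$, and delete vertices until $n$ remain. The resulting graph $G$ satisfies
$$\frac{\alpha(G)}{n}\leq\Big(1+\frac{n'}{n}\Big)\frac{\alpha(G')}{n'}.$$
This operation does not increase the boxicity or the clique number, and does not decrease the girth.
\end{observation}

\subsection{Triangle-free graphs in three dimensions}

\begin{lemma}
\label{lemmaAlpha}
For all $k,m\geq2$, we have $\displaystyle\frac{\alpha(G_{k,m})}{|V(G_{k,m})|}\leq\frac1k+\frac1m$.
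\end{lemma}
\begin{proof}
Let $S$ be an independent set. Call a vertex $(s,w)\in S$ \emph{repeated} if $(r,w)\in S$ for some $r<s$. For each word $w$, at most one member of $S$ with that word is not repeated. So at most $m^k$ members of $S$ are not repeated.

Suppose that $(s,x)$ and $(s,y)$ are both repeated, where $x$ and $y$ lie on the same $s$-line and $x_s<y_s$. Then $S$ contains a vertex $(r,x)$ with $r<s$. This vertex is adjacent to $(s,y)$, which is a contradiction. So every $s$-line carries at most one repeated vertex of level $s$, and there are at most $km^{k-1}$ repeated vertices in all. Dividing $|S|\leq m^k+km^{k-1}$ by $km^k$ gives the lemma.
\end{proof}

\begin{theorem}
\label{theoremTriangleFree}
As $n\to\infty$, there are triangle-free graphs $G$ on $n$ vertices with $\boxi(G)\leq3$ and
$$\alpha(G)\leq(1+o(1))\,\frac{n\log\log n}{\log n}.$$
In particular, $f_3(n)\geq(1-o(1))\log n/\log\log n$.
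\end{theorem}
\begin{proof}
Put $\lambda=\log n$, $m=\floor{\lambda}$ and $k=\floor{\lambda/\log\lambda}-2$. The number of vertices of $G_{k,m}$ is
$$km^k\leq\lambda\cdot\lambda^{\lambda/\log\lambda-2}=n/\lambda.$$
This graph is triangle-free by Lemma \ref{lemmaTriangle} and has boxicity at most $3$ by Theorem \ref{theoremThree}. Since $1/k+1/m=(1+o(1))(\log\lambda)/\lambda$, the result follows from Lemma \ref{lemmaAlpha} and Observation \ref{observationPadding}.
\end{proof}

\begin{corollary}
\label{corollaryOmega}
Let $\omega=\omega(n)\geq2$ be an integer with $n/\omega\to\infty$. There are graphs $G$ on $n$ vertices with boxicity at most $3$, clique number at most $\omega$, and
$$\chi(G)\geq(1-o(1))\floor{\frac{\omega}{2}}\frac{\log(n/\omega)}{\log\log(n/\omega)}.$$
\end{corollary}
\begin{proof}
Let $j=\floor{\omega/2}$. Take the $\floor{n/j}$ boxes given by Theorem \ref{theoremTriangleFree} and use each of them $j$ times. The clique number is now at most $2j$, and the independence number is unchanged. This gives the bound on $\chi$, which survives adding isolated boxes to bring the total to $n$.
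\end{proof}

\subsubsection*{Tightness of Corollary \ref{corollaryOmega}}

Chalermsook and Walczak \cite{CW} coloured rectangles with $O(\omega\log\omega)$ colours, and the argument of Theorem \ref{theoremUpper} turns this into $O(\omega\log\omega\log n)$ colours in $\R^3$. So for $\omega\leq n^{1-\varepsilon}$, the corollary is tight up to a factor of $O_\varepsilon(\log\omega\log\log n)$.

\subsection{Girth}

To remove the short cycles of $G_{k,m}$, we use random sampling followed by deletion. We control the independent sets of the sample by the container method of Kleitman and Winston \cite{KW}, which was also applied to boxes in \cite{Tomon}. Throughout this subsection, $N=m^k$, so that $G_{k,m}$ has $kN$ vertices. The first step is a robust form of Lemma \ref{lemmaAlpha}.

\begin{lemma}
\label{lemmaDegree}
Let $m\geq k$, and let $U\subseteq V(G_{k,m})$ have size $\gamma kN$, where $\gamma\geq8/k$. Then the subgraph induced on $U$ has a vertex of degree at least $\gamma^2km/16$.
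\end{lemma}
\begin{proof}
Call $(s,w)\in U$ \emph{deep} if $U$ contains at least $\gamma k/2$ vertices $(r,w)$ with $r<s$. For each word, at most $\gamma k/2+1\leq3\gamma k/4$ members of $U$ with that word are not deep. Hence there are at least $\gamma kN/4$ deep vertices.

There are $kN/m$ ways to choose a level $s$ and an $s$-line. So some $s$-line carries at least $\gamma m/4\geq2$ deep vertices of level $s$. Among them, let $v$ have the largest letter in position $s$. If $(s,x)$ is any of the others, then $v$ is adjacent to every $(r,x)\in U$ with $r<s$. So $v$ has at least $(\gamma m/4-1)\gamma k/2\geq\gamma^2km/16$ neighbours in $U$.
\end{proof}

\begin{lemma}
\label{lemmaContainers}
Let $m\geq k$ and $8/k\leq\beta\leq1$. For every independent set $S$ of $G_{k,m}$, there are a subset $T\subseteq S$ and a set $U(T)$ of vertices, disjoint from $T$ and depending only on $T$, such that
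$$S\subseteq T\cup U(T),\qquad |T|\leq\frac{17N}{\beta m},\qquad |U(T)|\leq\beta kN.$$
\end{lemma}
\begin{proof}
Begin with $U=V(G_{k,m})$ and $T=\emptyset$. While $|U|>\beta kN$, pick a vertex $v$ of maximum degree in the subgraph induced on $U$, breaking ties by a fixed order. If $v\notin S$, remove $v$ from $U$. If $v\in S$, add $v$ to $T$, and remove $v$ and its neighbours from $U$. At all times, $S\subseteq T\cup U$ and $T\cap U=\emptyset$. The process runs identically if $S$ is replaced by the final set $T$, so the final set $U$ depends only on $T$.

Write $|U|=\gamma kN$. By Lemma \ref{lemmaDegree}, each addition to $T$ lowers $\gamma$ by at least $\gamma^2m/(16N)$. Unless $U$ becomes empty, it therefore raises $1/\gamma$ by at least $m/(16N)$. Just before the last addition we have $1/\gamma<1/\beta$. Hence $|T|\leq1+16N/(\beta m)\leq17N/(\beta m)$.
\end{proof}

\begin{lemma}
\label{lemmaSample}
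There is an absolute constant $k_0$ such that, for all $k\geq k_0$ and $g\geq3$, the graph $G_{k,k^g}$ has a non-empty induced subgraph $G'$ of girth greater than $g$ with
$$\frac{\alpha(G')}{|V(G')|}\leq182\sqrt{\frac{\ln k}{k}}.$$
\end{lemma}
\begin{proof}
Let $m=k^g$ and $\beta=7\sqrt{(\ln k)/k}$. Form a set $X$ by keeping each vertex of $G_{k,m}$ independently with probability $p=1/(10m)$. Its expected size is $\mu=kN/(10m)$. Since $N/m\geq k$, we have $\beta\mu\to\infty$ as $k\to\infty$, uniformly in $g$. By Chebyshev's inequality, $|X|\geq3\mu/4$ with probability at least $1-16/\mu$.

\begin{claim}
\label{claimCycles}
With probability at least $3/5$, we can destroy all the cycles of length at most $g$ in $X$ by deleting at most $\mu/4$ vertices.
\end{claim}

We distinguish two kinds of cycle.

\medskip
\noindent\emph{Case} 1 (all the edges have the same direction $s$). The words on such a cycle lie on a single $s$-line. Every edge of the cycle has an end of level $s$, so the cycle contains two vertices of level $s$. The expected number of pairs in $X$ that have the same level $s$ and lie on the same $s$-line, summed over $s$, is
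$$\frac{kN}{m}\binom m2p^2\leq\frac{\mu}{20}.$$
Deleting one vertex from each such pair destroys all the cycles of this kind.

\medskip
\noindent\emph{Case} 2 (at least two directions occur). We count these cycles by walking around them. For a cycle of length $\ell$, there are at most $k^\ell$ choices for the sequence of levels, and this sequence determines the direction of every edge. There are $N$ choices for the first word. Each edge changes only the letter in the position given by its direction, and there are at most $m$ ways to do so. The last edge in any given direction has no choice, because it must restore the letter of the first word. So there are at most $k^\ell Nm^{\ell-2}$ such cycles of length $\ell$. For $k\geq20$, the expected number of them in $X$, over all $\ell\leq g$, is at most
$$\sum_{\ell=3}^g\Big(\frac{k}{10}\Big)^\ell\frac{N}{m^2}\leq2\Big(\frac{k}{10}\Big)^g\frac{N}{m^2}\leq\frac{N}{500m}\leq\frac{\mu}{20}.$$
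We delete one vertex from each of them.

\medskip
The expected number of deletions is at most $\mu/10$, so Claim \ref{claimCycles} follows from Markov's inequality.

\begin{claim}
\label{claimIndependent}
With probability at least $1-e^{-4\beta\mu}$, every independent subset of $X$ has at most $13\beta\mu$ vertices.
\end{claim}

Put $q=17N/(\beta m)=170\mu/(\beta k)$ and $h=\ceil{8\beta\mu}$. For large $k$, Lemma \ref{lemmaContainers} applies, and we have
$$q\leq\mu,\qquad \frac{e\mu}{q}\leq k,\qquad q\ln k=\frac{170}{49}\beta\mu\leq4\beta\mu,\qquad q+h\leq13\beta\mu.$$
If $X$ contains an independent set with at least $q+h$ vertices, then it contains one of the sets $T$ of Lemma \ref{lemmaContainers} together with $h$ vertices of $U(T)$. Since $p|U(T)|\leq\beta\mu$, the probability of this is at most
$$\sum_{0\leq j\leq q}\binom{kN}{j}p^j\cdot\frac{(\beta\mu)^h}{h!}
\leq\Big(\frac{e\mu}{q}\Big)^q\Big(\frac{e\beta\mu}{h}\Big)^h
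\leq e^{q\ln k-h}\leq e^{-4\beta\mu}.$$
The first step uses $\sum_{j\leq q}\mu^j/j!\leq(\mu/q)^q\sum_{j\geq0}q^j/j!$, and the second uses $8>e^2$. This proves Claim \ref{claimIndependent}.

For large $k$, there is thus a set $X$ of at least $3\mu/4$ vertices that has the properties in both claims. After the deletions, it induces a graph $G'$ of girth greater than $g$ with $|V(G')|\geq\mu/2$ and $\alpha(G')\leq13\beta\mu$. The ratio is at most $26\beta$, as required.
\end{proof}

\begin{theorem}
\label{theoremGirth}
There is an absolute constant $C$ such that, for all $g\geq3$ and $n\geq16$, there is a graph $G$ on $n$ vertices with $\boxi(G)\leq3$, girth greater than $g$, and
$$\alpha(G)\leq Cn\,\log\log n\,\sqrt{\frac{g}{\log n}}.$$
\end{theorem}
\begin{proof}
Let $k=\floor{\log n/(2g\log\log n)}$. If $k<k_0$, then the right-hand side is at least $n$ for a large enough $C$, and an edgeless graph will do.

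Otherwise, take the graph $G'$ of Lemma \ref{lemmaSample}. Being an induced subgraph of $G_{k,k^g}$, it has boxicity at most $3$. Since $k\leq\log n$, it has at most $k^{gk+1}\leq k^{2gk}\leq n$ vertices. As $\ln k\leq\log\log n$ and $k\geq\log n/(4g\log\log n)$, we have
$$\sqrt{\frac{\ln k}{k}}\leq2\log\log n\,\sqrt{\frac{g}{\log n}}.$$
Observation \ref{observationPadding} completes the proof.
\end{proof}

\subsection{Higher dimensions}

A product of boxes is a box, so $t$ copies of $G_{k,m}$ can be combined in $\R^{3t}$. The full product contains cliques of size $2^t$. We avoid these by allowing only certain combinations of levels.

\begin{definition}
\label{definitionProduct}
For a non-empty set $\C\subseteq[k]^t$, the graph $G_{k,m}(\C)$ has as vertices the pairs $(s,\bw)$, where $s=(s_1,\ldots,s_t)\in\C$ and $\bw=(w^1,\ldots,w^t)\in([m]^k)^t$. The \emph{$i$-th projection} of $(s,\bw)$ is the vertex $(s_i,w^i)$ of $G_{k,m}$. Two distinct vertices are adjacent if, for every $i\in[t]$, their $i$-th projections are equal or adjacent.
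\end{definition}

By Theorem \ref{theoremThree}, $\boxi(G_{k,m}(\C))\leq3t$: represent each vertex by the product of the boxes of its projections.

\begin{lemma}
\label{lemmaProductAlpha}
If $m\geq t|\C|^2$, then $\displaystyle\frac{\alpha(G_{k,m}(\C))}{|V(G_{k,m}(\C))|}\leq\frac{3}{2|\C|}$.
\end{lemma}
\begin{proof}
Let $S$ be an independent set. Fix distinct $s,s'\in\C$, and let $A$ be the set of all $\bw$ for which both $(s,\bw)$ and $(s',\bw)$ lie in $S$. We regard $\bw$ as a point of the grid $[m]^{kt}$. Define a non-zero vector $\delta=(\delta^1,\ldots,\delta^t)$ by
$$\delta^i=\begin{cases}
\ \ \mathbf{e}_{s'_i}&\mbox{if } s_i<s'_i,\\
-\mathbf{e}_{s_i}&\mbox{if } s_i>s'_i,\\
\ \ 0&\mbox{if } s_i=s'_i,
\end{cases}$$
where $\mathbf{e}_1,\ldots,\mathbf{e}_k$ are the unit vectors of $\mathbb{Z}^k$. If $\bw$ and $\bw+j\delta$ are in the grid and $j\geq1$, then $(s,\bw)$ and $(s',\bw+j\delta)$ are adjacent, by Definitions \ref{definitionG} and \ref{definitionProduct}. So $A$ has at most one point in each maximal progression $\bw,\bw+\delta,\bw+2\delta,\ldots$ of the grid.

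The first point $\bw$ of such a progression has $\bw-\delta$ outside the grid. Hence one of at most $t$ specified letters of $\bw$ takes a specified extreme value. It follows that $|A|\leq tm^{kt-1}$.

Let $a(\bw)$ be the number of $s\in\C$ with $(s,\bw)\in S$. Since $a\leq1+\binom a2$ for every integer $a\geq0$,
$$|S|=\sum_{\bw}a(\bw)\leq m^{kt}+\binom{|\C|}{2}tm^{kt-1}\leq\frac32m^{kt}.$$
The graph has $|\C|m^{kt}$ vertices, so the lemma follows.
\end{proof}

For $\omega=2$, the next lemma is the usual probabilistic bound for perfect hash families (see Fredman and Koml\'os \cite{FK}).

\begin{lemma}
\label{lemmaCode}
For $k,\omega\geq2$ and $t\geq1$, there is a set $\C\subseteq[k]^t$ with $|\C|\geq2^{-t-1}k^{t(1-1/\omega)}$ such that any $\omega+1$ distinct members of $\C$ take at least three values in some coordinate.
\end{lemma}
\begin{proof}
Call an $(\omega+1)$-subset of $[k]^t$ \emph{bad} if it takes at most two values in every coordinate. A bad set lies in a product of $t$ two-element sets. So the number of bad sets is at most
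$$\binom k2^t\binom{2^t}{\omega+1}\leq\frac{k^{2t}2^{t\omega}}{6}.$$
Keep each point of $[k]^t$ independently with probability $p=2^{-t}k^{-t/\omega}$. The expected number of points kept is $pk^t$, and the expected number of bad sets kept is at most $pk^t/6$. For some outcome, deleting one point from each surviving bad set leaves at least $pk^t/2$ points.
\end{proof}

\begin{theorem}
\label{theoremHigher}
Let $d\geq3$, $\omega\geq2$ and $t=\floor{d/3}$. For all large $n$, there is a graph $G$ on $n$ vertices with $\boxi(G)\leq d$, clique number at most $\omega$, and
$$\alpha(G)\leq C_d\,n\Big(\frac{\log\log n}{\log n}\Big)^{t(1-1/\omega)},$$
where $C_d$ depends only on $d$. In particular, $f_d(n)\in\Omega\big((\log n/\log\log n)^{\floor{d/3}/2}\big)$ for every fixed $d\geq3$.
\end{theorem}
\begin{proof}
Let $k=\floor{c_d\log n/\log\log n}$ and $m=tk^{2t}$, and take $\C$ from Lemma \ref{lemmaCode}. The graph $G'=G_{k,m}(\C)$ has at most $k^tm^{kt}$ vertices, which is at most $n$ if $c_d>0$ is small enough. Its boxicity is at most $3t\leq d$.

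Suppose that $G'$ has a clique $Q$ of size $\omega+1$. If two vertices of $Q$ had the same vector of levels, then all their projections would be equal, because distinct vertices of one level of $G_{k,m}$ are not adjacent. So the $\omega+1$ vectors of levels are distinct. By the choice of $\C$, they take three different values in some coordinate $i$. The corresponding $i$-th projections form a triangle in $G_{k,m}$, contradicting Lemma \ref{lemmaTriangle}.

Since $m\geq t|\C|^2$, Lemma \ref{lemmaProductAlpha} gives $\alpha(G')/|V(G')|\leq3\cdot2^{t}k^{-t(1-1/\omega)}$. The theorem follows from Observation \ref{observationPadding}.
\end{proof}

\section{Discussion and open problems}
\label{sectionOpen}

The factor $\log\log n$ in Theorem \ref{theoremTriangleFree} cannot be removed by a better analysis of our graphs. The level is a proper colouring of $G_{k,m}$, and so is the sum of the letters modulo $m$. Together with Lemma \ref{lemmaAlpha}, this gives
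$$\tfrac12\min\{k,m\}\leq\chi(G_{k,m})\leq\min\{k,m\}.$$
So these graphs need at least $\chi^{\chi+1}$ vertices to reach chromatic number $\chi$. We have no improvement of Theorem \ref{theoremUpper} either.

\begin{openproblem}
Is $f_3(n)\in O(\log n/\log\log n)$?
\end{openproblem}

For $d\geq4$, the power of $\log n$ lies between $\max\{1,\floor{d/3}/2\}$ and $d-2$. With unbounded clique number, Tomon's construction shows that each further dimension contributes a logarithmic factor. Our products use many dimensions for each such factor, and we do not know whether this is necessary. The first undecided case is the following.

\begin{openproblem}
Is $f_4(n)=(\log n)^{1+o(1)}$?
\end{openproblem}

Theorem \ref{theoremGirth} shows that forbidding all the cycles up to a fixed length costs at most a square root, apart from factors of $\log\log n$. The square root enters through the quadratic dependence on $\gamma$ in Lemma \ref{lemmaDegree}. That dependence is unavoidable in $G_{k,m}$, as the set of vertices $(s,w)$ with $w_s\leq\gamma m$ shows.

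\begin{openproblem}
For every fixed $g$, are there graphs on $n$ vertices with boxicity at most $3$, girth greater than $g$, and chromatic number $(\log n)^{1-o(1)}$?
\end{openproblem}

\end{document}
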